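\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bc}{\mathbf C}
\newcommand{\br}{\mathbf R}
\newcommand{\bk}{\mathbf K}
\newcommand{\hs}{\mathcal H}
\newcommand{\ol}{\overline}
\newcommand{\mn}[1]{\Vert#1\Vert}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}

\begin{document}

\title[Local nonsolvability]{Local nonsolvability of the complex
Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the local solvability of the complex and
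the real Monge--Amp\`ere equations
\begin{equation}\label{ma}
\det\Big(\frac{\partial^2u}{\partial z_j\partial\ol z_k}\Big)=f
\ \text{ in }\bc^n,\qquad
\det\Big(\frac{\partial^2u}{\partial x_j\partial x_k}\Big)=f
\ \text{ in }\br^n,
\end{equation}
where $n\ge2$. Here $f$ is a given real valued $C^\infty$ function, and
one looks for a real valued solution $u$ in some neighborhood of a given
point, with no boundary conditions. If $f$ is analytic, such a solution
is given by the Cauchy--Kovalevskaya theorem, and if $f$ is positive it
is given by elliptic theory. At a zero of $f$ the equations degenerate
and may change type.

For the real equation there are existence theorems under conditions on
the sign of $f$. Lin \cite{Lin1}, \cite{Lin2} found solutions of any
prescribed finite smoothness in the plane, both when $f\ge0$ and when
$df\ne0$. In higher dimensions the case $f\ge0$ was treated by Hong and
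Zuily \cite{HZ}, and changes of sign across a hypersurface by Han
\cite{Han}. For the complex equation, Kallel-Jallouli \cite{KJ} obtained
smooth solutions near zeros where $df\ne0$. These results leave open
whether every smooth $f$ is locally the determinant of a complex
Hessian, even when $n=2$.

The counterexamples that we know of concern two real variables. Khuri
\cite{Kh} gave nonsolvable equations in a wider class of Monge--Amp\`ere
equations in the plane. For the Darboux equation, which governs
isometric immersions of surfaces in $\br^3$, a smooth metric with no
local smooth immersion was recently constructed by OpenAI \cite{OAI}.
Luo and Wang \cite{LW} then excluded $C^2$ immersions as well.

We show here that the complex Monge--Amp\`ere equation in $\bc^2$ is not
locally solvable in general. There are smooth $f$ for which it has no
$C^5$ solution near any point of a prescribed closed nowhere dense set.
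When $n\ge3$ we prove the same for both equations in \eqref{ma}, among
functions whose Hessian has at most one negative eigenvalue, see
Theorem~\ref{mainthm}.

The plan of the construction is taken from \cite{OAI} and \cite{LW}. A
region where $f<0$ is surrounded by one where $f>0$. This forces
regularity from two sides, which is contradicted by a perturbation in
the middle. Copies of the region are made to accumulate at the boundary
of a ball, a device going back to \cite{NY}, and Baire's theorem is
applied. As in \cite{LW}, the perturbation has only finite smoothness.
The analysis in those papers uses that the equation is hyperbolic in two
variables where $f<0$. In $\bc^2$ the linearized equation is
ultrahyperbolic there, and its degeneracy is governed by a plane field
which need not be integrable. We therefore argue microlocally, showing
that the frequency grows in both directions along the bicharacteristics.
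The regularity then follows from a radial point estimate of the kind
introduced by Melrose \cite{Mel}, see also \cite{Vasy}, which we prove in
Bony's paradifferential calculus \cite{Bony}. The contradiction comes
from approximate solutions of the adjoint equation, as in H\"ormander's
necessary conditions for solvability \cite[Chapter~26]{Ho}.

\section{Statement of results}

We treat the two equations together. Let $\bk$ be $\br$ or $\bc$, put
$d=\dim_{\br}\bk$, and identify $\bk^n$ with $\br^m$, where $m=dn$. For
$1\le j\le n$, let $\partial_j=\ol\partial_j=\partial/\partial x_j$ if
$\bk=\br$. If $\bk=\bc$, let $\partial_j=2\partial/\partial z_j$ and
$\ol\partial_j=2\partial/\partial\ol z_j$. For a real valued function
$u$ the matrix
\[
\hs u=(h_{jk}),\qquad h_{jk}=\partial_j\ol\partial_ku,
\]
is Hermitian. Up to a positive constant factor, \eqref{ma} is the
equation
\begin{equation}\label{eq}
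\det\hs u=f.
\end{equation}
If $T\in GL_n(\bk)$ then $\hs(u\circ T)={}^tT\,(\hs u\circ T)\,\ol T$.

\begin{defn}\label{adm}
When $n=2$, every real valued $C^2$ function is called
\emph{admissible}. When $n\ge3$, a real valued $C^2$ function $u$ is
called admissible if $\hs u$ has at most one negative eigenvalue at each
point.
\end{defn}

For example, any function which is close in $C^2$ to a positive
semidefinite Hermitian form of rank $n-1$ is admissible. Perturbing such
a form is the usual way to solve \eqref{eq} near a zero of $f$.

For a closed set $E\subset\bk^n$, let $C^\infty_E$ be the Fr\'echet
space of real valued smooth functions on $\bk^n$ that vanish to infinite
order on $E$. Our main result is the following.

\begin{thm}\label{mainthm}
Let $n\ge2$, let $\bk=\br$ or $\bc$, and let $E\subset\bk^n$ be closed
and nowhere dense. For every $f$ in a residual subset of $C^\infty_E$,
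no point of $E$ has a neighborhood in which \eqref{eq} has an admissible
$C^5$ solution.
\end{thm}

\begin{cor}\label{cor}
There is a real valued $f\in C^\infty(\bc^2)$ such that
\[
u_{z_1\ol z_1}u_{z_2\ol z_2}-|u_{z_1\ol z_2}|^2=f
\]
has no real valued $C^5$ solution in any neighborhood of the origin.
\end{cor}

\begin{exe}
A smooth closed real $(1,1)$-form is locally equal to
$i\partial\ol\partial u$ with $u$ smooth and real valued. By the
corollary, every complex surface carries a smooth real $4$-form which,
near a given point, is not the square of such a form. In particular, it
is not locally the square of the Chern form of a smooth Hermitian line
bundle.
\end{exe}

\begin{rem}
The set $E$ may have positive measure. It cannot be allowed to have
interior points, since $u=0$ is a solution near such points. For
$\bk=\br$ and $n=2$ the theorem is an analogue for \eqref{eq} of the
results in \cite{OAI} and \cite{LW}, so its main interest lies in the
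other cases. We do not know whether admissibility can be dropped when
$n\ge3$.
\end{rem}

The theorem will be deduced from an obstruction on a fixed ball. Write
$B_r=\{x\in\br^m:|x|<r\}$ and $J=\operatorname{diag}(0,1,\dots,1)$. Fix a
real valued $\chi_0\in C_0^\infty(B_{1/2})$ which is equal to $1$ near
$0$, and put
\begin{equation}\label{Fdef}
F(x)=|x|^2-1+\kappa\chi_0(x)|x|^\gamma .
\end{equation}

\begin{prop}\label{modelprop}
There exist $\varepsilon>0$ and $\gamma_0$, depending only on $n$ and
$\bk$, with the following property. Let $\gamma\ge\gamma_0$ be an odd
integer, let $0<\delta\le\varepsilon$, and let $\kappa>0$ satisfy
$\mn{\kappa\chi_0|x|^\gamma}_{C^2}\le\varepsilon$. Then there is no real
valued $u\in C^4(\ol B_3)$ such that
\begin{equation}\label{model}
\det\hs u=\delta F,\qquad \mn{\hs u-J}_{C^2(\ol B_3)}\le\varepsilon .
\end{equation}
\end{prop}

In Sections~\ref{normsec}--\ref{wkbsec} we assume that $u$ satisfies
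\eqref{model}, and derive a contradiction. Theorem~\ref{mainthm} is then
proved in Section~\ref{pfsec}.

\section{The normal form}\label{normsec}

For any real valued $u\in C^4$, let $M_{jk}$ be the cofactor of $h_{jk}$
in $\hs u$. The linearization of $\det\hs$ at $u$ is
\begin{equation}\label{Ldef}
L=\sum_{j,k=1}^nM_{jk}\partial_j\ol\partial_k
=\sum_{j,k=1}^mA_{jk}\partial_{x_j}\partial_{x_k},
\end{equation}
where $A=(A_{jk})$ is real and symmetric. Since $h_{jk}$ has a
potential, the cofactors satisfy $\sum_j\partial_jM_{jk}=0$ and
$\sum_k\ol\partial_kM_{jk}=0$. Thus $L$ is formally selfadjoint, that is,
\begin{equation}\label{div}
\sum_j\partial_{x_j}A_{jk}=0,\qquad 1\le k\le m.
\end{equation}
We denote its symbol by $p(x,\xi)=-\sum A_{jk}\xi_j\xi_k$.

Now assume \eqref{model}. In this section and the next, the constants in
the $O$ terms depend only on $m$, and $\varepsilon$ is taken sufficiently
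small. In particular, $F<0$ in $B_1$ and $F>0$ outside $\ol B_1$.

Write $x=(t,w)\in\bk\times\bk^{n-1}=\br^d\times\br^{m-d}$. The block
$C=(h_{\alpha\beta})_{\alpha,\beta\ge2}$ is close to the identity, so we
can define $l_1=1$ and $l_2,\dots,l_n$ by
\begin{equation}\label{ldef}
\sum_jl_jh_{j\beta}=0,\qquad\beta\ge2.
\end{equation}
Put $Z=\sum l_j\partial_j$. Replacing the first basis vector by $l$ is a
change of basis of determinant $1$. It turns $\hs u$ into the block
diagonal matrix with blocks $S$ and $C$, where
\begin{equation}\label{Sdef}
S=\sum_{j,k}l_j\ol l_kh_{jk}=\delta F/\det C .
\end{equation}
Computing the cofactors in the new basis, we get
\begin{equation}\label{pform}
p=-\det C\,\big(|\w{Z,\xi}|^2+S\,q(x,\xi_w)\big).
\end{equation}
Here $\xi_w$ is the part of $\xi$ dual to $w$, and $q$ is the positive
definite form dual to $C$. Its coefficients differ from those of
$|\xi_w|^2$ by $O(\varepsilon)$ in $C^2$.

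We have $Z=Z_1$ if $d=1$ and $Z=Z_1-iZ_2$ if $d=2$, with real vector
fields
\[
Z_j=\partial_{t_j}+\mu_j\cdot\partial_w,\qquad
\mn{\mu_j}_{C^2}=O(\varepsilon).
\]
When $d=2$ we need to know that these almost commute. Apply $\ol Z$ to
\eqref{ldef}, and apply $\ol\partial_\beta$ to the sum in \eqref{Sdef}.
In the latter, the terms in which $l$ or $\ol l$ is differentiated vanish
by \eqref{ldef}, since $l_1$ is constant. This gives
\[
\sum_{\alpha\ge2}(\ol Zl_\alpha)h_{\alpha\beta}
=-\sum_{j,k}l_j\ol l_k\,\partial_j\ol\partial_k\ol\partial_\beta u
=-\ol\partial_\beta S,\qquad\beta\ge2.
\]
As $\mn S_{C^2}=O(\delta)$, we find that
$\mn{\ol Zl_\alpha}_{C^1}=O(\delta)$. Since
$[Z,\ol Z]=2i[Z_1,Z_2]$, it follows that
\begin{equation}\label{bracket}
\mn{[Z_1,Z_2]}_{C^1}=O(\delta).
\end{equation}
This bracket has no $\partial_t$ component.

For $(t,y)\in\ol B_{5/2}$, let $Y(t,y)$ be the value at $r=1$ of the
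solution of
\[
dw/dr=\sum_jt_j\mu_j(rt,w),\qquad w(0)=y.
\]
The map $(t,y)\mapsto(t,Y(t,y))$ fixes the origin and differs from the
identity by $O(\varepsilon)$ in $C^2$. We use $(t,y)$ as coordinates near
$\ol B_2$, with dual variables $(\tau,\eta)$. Then
$Z_j=\partial_{t_j}+c_j\cdot\partial_y$ with $c_j\in C^1$, and
$\sum t_jZ_j=t\cdot\partial_t$ by construction.

Write $[Z_k,Z_j]=\Omega_{kj}\cdot\partial_y$. Computing the bracket of
$t\cdot\partial_t=\sum t_kZ_k$ with $Z_j$ in two ways, we obtain
$(t\cdot\partial_t+1)c_j=\sum_kt_k\Omega_{kj}$. Hence
\[
c_j(t,y)=\int_0^1\sum_krt_k\Omega_{kj}(rt,y)\,dr .
\]
By \eqref{bracket} we have $\mn{c_j}_{C^1}=O(\delta)$, and $c_1=0$ when
$d=1$. Also, $\xi_w={}^t(\partial_yY)^{-1}\eta$ does not depend on
$\tau$. Inserting this in \eqref{pform}, we have proved the following.

\begin{prop}\label{normprop}
In the coordinates $(t,y)$ we have $p=(\det C)\,p_0$, where
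\begin{equation}\label{p0}
p_0=\delta\,G(t,y,\eta)-\sum_{j=1}^d(\tau_j+c_j\cdot\eta)^2 .
\end{equation}
Here $\mn{c_j}_{C^1}=O(\delta)$, and $G$ is a quadratic form in $\eta$
whose coefficients differ from those of $(1-|t|^2-|y|^2)|\eta|^2$ by
$O(\varepsilon)$ in $C^1$.
\end{prop}

\section{The Escape Function}

Let
\[
\Sigma=\{(x,\xi):|x|\le2,\ \xi\ne0,\ p(x,\xi)=0\},
\]
and let $H_p=\partial_\xi p\cdot\partial_x-\partial_xp\cdot\partial_\xi$
be the Hamilton vector field. By \eqref{pform}, $\Sigma$ lies over
$\ol B_1$. By \eqref{p0}, we have $\eta\ne0$ and
$|\tau|=O(\sqrt\delta)|\eta|$ on $\Sigma$. Put
\[
V=y\cdot\partial_y+\tfrac12t\cdot\partial_t,\qquad N=|\eta|,\qquad
\theta=\w{V,\xi}/N .
\]
Then $\theta=y\cdot\eta/|\eta|+O(\sqrt\varepsilon)$ on $\Sigma$.

We write
\[
p_0=\delta(1-|t|^2-|y|^2)|\eta|^2-|\tau|^2+R.
\]
The remainder $R$ is a sum of terms $\eta_j\eta_k$ with coefficients that
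are $O(\delta\varepsilon)$ in $C^1$, and of terms $\tau_j\eta_k$ with
coefficients that are $O(\delta)$ in $C^1$. On $\Sigma$, therefore, $R$,
$\partial_{t,y}R$, $\tau\cdot\partial_\tau R$ and
$\eta\cdot\partial_\eta R$ are all $O(\delta\sqrt\varepsilon)N^2$. Using
$p_0=0$ to eliminate $|\tau|^2$, we find on $\Sigma$ that
\begin{align*}
H_{p_0}\w{V,\xi}
&=(\eta\cdot\partial_\eta-y\cdot\partial_y)p_0
 +\tfrac12(\tau\cdot\partial_\tau-t\cdot\partial_t)p_0\\
&=\delta N^2\big(1+|y|^2+O(\sqrt\varepsilon)\big),\\
H_{p_0}N&=-\eta\cdot\partial_yp_0/N
 =\delta N^2\big(2\theta+O(\sqrt\varepsilon)\big).
\end{align*}
Since $|y|^2\ge\theta^2-O(\sqrt\varepsilon)$, this gives
\[
H_{p_0}\theta=\delta N\big(1+|y|^2-2\theta^2+O(\sqrt\varepsilon)\big)
\ge\delta N\big(1-\theta^2-O(\sqrt\varepsilon)\big).
\]
On $\Sigma$ we have $H_p=(\det C)H_{p_0}$ with $\det C>0$. We now fix
$\varepsilon$ so small that
\begin{equation}\label{escape}
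\begin{aligned}
H_p\theta&>0&&\text{on }\Sigma\cap\{|\theta|\le3/4\},\\
H_pN&>0&&\text{on }\Sigma\cap\{\theta\ge1/2\}.
\end{aligned}
\end{equation}
No uniformity in $u$, $\delta$ or $\gamma$ is needed after this point.

Return to the original coordinates. There the vector field $V$ and the
quadratic form $N^2$ have $C^1$ coefficients. The conditions
\eqref{escape} are strict inequalities on compact subsets of the cosphere
bundle, so they persist under small $C^1$ perturbations of these
coefficients. We may thus make $V$ and $N^2$ smooth and make $N^2$
positive definite, keeping $V(0)=0$. After modifying them away from
$\ol B_1$, we obtain the following.

\begin{prop}\label{escprop}
There exist a real vector field $V\in C_0^\infty(\br^m)$ with $V(0)=0$,
and a smooth positive definite quadratic form $N(x,\xi)^2$ which equals
$|\xi|^2$ for large $|x|$, such that $N$ and $\theta=\w{V,\xi}/N$ satisfy
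\eqref{escape}.
\end{prop}

Note that $\theta$ is odd in $\xi$ and vanishes when $x=0$.

\section{The Regularity of the Solution}

Where $1<|x|<3$ the operator $L$ is elliptic and $F$ is smooth, so $u$ is
smooth there by Schauder theory. Multiply $u$ by a real function in
$C_0^\infty(B_3)$ which equals $1$ on $B_{5/2}$. From now on, $u$ denotes
this product, and $A$, $L$ and $p$ are defined on $\br^m$ in terms of it.
This does not affect $\Sigma$, \eqref{div} or \eqref{escape}. We now have
$u\in C_0^4$, and $u$ is smooth outside $\ol B_1$. The function
$g=\det\hs u$ satisfies
\begin{equation}\label{gform}
g-\delta\kappa\chi_0|x|^\gamma\in C_0^\infty(\br^m).
\end{equation}
Thus $g$ is smooth outside the origin, and $g\in H^s$ for
$s<\sigma$, where
\[
\sigma=\gamma+m/2.
\]

We recall what we need from the paradifferential calculus, see
\cite{Bony} and \cite[Chapters 5--6]{Met}. For a noninteger $\rho>0$, let
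$\Gamma^r_\rho$ consist of the symbols $a(x,\xi)$ with
\[
\mn{\partial_\xi^\alpha a(\cdot,\xi)}_{C^\rho}
\le C_\alpha\w\xi^{r-|\alpha|}\qquad\text{for all }\alpha.
\]
The operator $T_a$ is obtained by cutting off the $x$-frequencies of
$a(\cdot,\xi)$ at a small multiple of $|\xi|$. The values of $a$ for
$|\xi|\le1$ are immaterial and will be ignored. An operator has order $r$
if it is bounded from $H^s$ to $H^{s-r}$ for all $s$.
\begin{enumerate}
\item[(a)] If $a\in\Gamma^r_\rho$ then $T_a$ has order $r$. If $a$ is in
the usual class $S^r$, then $T_a-a(x,D)$ has order $-\infty$.
\item[(b)] If $a\in\Gamma^r_\rho$ and $b\in\Gamma^{r'}_\rho$, then
\[
T_aT_b-\sum_{|\alpha|<\rho}T_{\partial_\xi^\alpha aD_x^\alpha b/\alpha!}
\qquad\text{and}\qquad
T_a^*-\sum_{|\alpha|<\rho}T_{\partial_\xi^\alpha D_x^\alpha\ol a/\alpha!}
\]
have orders $r+r'-\rho$ and $r-\rho$, respectively.
\item[(c)] If $\Phi$ is a polynomial with $\Phi(0)=0$, and
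$U\in C^\rho\cap H^s$ with $s>0$, then
$\Phi(U)-T_{\Phi'(U)}U\in H^{s+\rho}$.
\end{enumerate}
The bounds in (a) and (b) are uniform on bounded sets of symbols.

Put $P=T_p$. Since $p\in\Gamma^2_{3/2}$ is real, (b) and \eqref{div} show
that
\begin{equation}\label{sa}
P-P^*\quad\text{has order }1/2.
\end{equation}
By (c) we have
\begin{equation}\label{paralin}
Pu-g\in H^{s-2+\rho}\qquad\text{if }u\in H^s\cap C^{2+\rho}\text{ and }s>2.
\end{equation}

The next lemma gains regularity without assuming any at the part of the
boundary where $\theta=\theta_0$.

\begin{lem}\label{gainlem}
Let $s\ge4$ and $|\theta_0|<1/2$, and put
$\Omega=\{(x,\xi):|x|\le2,\ \theta\ge\theta_0\}$. Assume that
$v\in H^{s-1/4}$ is smooth outside $\ol B_1$, and that $Pv\in H^{s-1}$
microlocally at every point of $\Omega$. Then $v\in H^s$ microlocally
where $\theta>\theta_0$.
\end{lem}

\begin{proof}
Take a real $\chi\in C_0^\infty(B_2)$ equal to $1$ on $B_{3/2}$. Take
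$0\le\psi\in C^\infty(\br)$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on
$[3/4,\infty)$. With a large constant $\Lambda$, put
\[
W(\theta)=\exp\Big(-\Lambda\int_\theta^1
\frac{\psi(r)\,dr}{(r-\theta_0)^2}\Big),\qquad\theta>\theta_0,
\]
and $W(\theta)=0$ for $\theta\le\theta_0$. Then $W$ is smooth and flat at
$\theta_0$. For $0<\nu\le1$ define
\[
b=\frac{\chi(x)W(\theta)N^{s-1/2}}{1+\nu N},\qquad
e=\frac{N^{1/2}\,b}{\theta-\theta_0}.
\]
These symbols are supported in $\Omega$, and they are bounded in
$S^{s-1/2}$ and $S^s$, respectively. For fixed $\nu$ their orders are
lower by one. All constants below are independent of $\nu$, but may
depend on $v$.

Differentiation gives $H_p(b^2)=2e^2k+k_1$, where
\[
k=\Lambda\psi(\theta)\frac{H_p\theta}N
+\Big(s-\frac12-\frac{\nu N}{1+\nu N}\Big)
(\theta-\theta_0)^2\frac{H_pN}{N^2}
\]
is bounded in $\Gamma^0_{1/2}$. The term $k_1$ is bounded in
$\Gamma^{2s}_{1/2}$ and supported where $3/2\le|x|\le2$.

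By \eqref{escape}, the first term in $k$ is nonnegative on
$\Sigma\cap\Omega$. The second term has a positive lower bound on
$\Sigma\cap\{\theta\ge1/2\}$. On
$\Sigma\cap\{\theta_0\le\theta\le1/2\}$ the first term dominates if
$\Lambda$ is large. So $k$ has a positive lower bound on
$\Sigma\cap\Omega$. By compactness there are $c,C_1>0$ and a symbol
$0\le\omega\in S^0$, vanishing in a conic neighborhood of $\Omega$, such
that
\[
k+C_1p^2N^{-4}+\omega\ge2c
\]
everywhere. The left hand side minus $c$ is then the square of a real
symbol which is bounded in $\Gamma^0_{1/2}$. With $v_\nu=T_ev\in L^2$,
it follows from (b) that
\begin{multline*}
c\mn{v_\nu}^2\le\re\w{T_kv_\nu,v_\nu}+C_1\mn{T_{pN^{-2}}v_\nu}^2\\
+\re\w{T_\omega v_\nu,v_\nu}+C\mn{v_\nu}^2_{H^{-1/4}}.
\end{multline*}
The last three terms are bounded. Indeed, $v_\nu$ is bounded in
$H^{-1/4}$ and $T_\omega T_e$ has order $-\infty$. Moreover,
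$T_{pN^{-2}}T_e-T_{eN^{-2}}P$ has order $s-1$, and $T_{eN^{-2}}Pv$ is
bounded in $L^2$ by assumption. Thus
\begin{equation}\label{garding}
c\mn{v_\nu}^2\le\re\w{T_kv_\nu,v_\nu}+C.
\end{equation}

Let $B=T_b^*T_b$. For fixed $\nu$ this operator has order $2s-3$, which
justifies the identity
\[
2\im\w{T_bPv,T_bv}=\w{i(P^*B-BP)v,v}.
\]
By (b) and \eqref{sa} we have
\[
i(P^*B-BP)=2T_e^*T_kT_e+T_{k_1}
\]
modulo operators of order $2s-1/2$, uniformly in $\nu$. Such operators
contribute bounded terms, since $v\in H^{s-1/4}$. So does $T_{k_1}$.
In fact, modulo an operator of order $2s-1/2$ it equals
$T_{k_1}\chi_1$, where $\chi_1\in C_0^\infty$ is supported outside
$\ol B_1$ and equals $1$ near $\{3/2\le|x|\le2\}$, and
$\chi_1v\in C_0^\infty$.

Finally, $T_bPv$ is bounded in $H^{-1/2}$ by assumption. Since
$N^{1/2}b=(\theta-\theta_0)e$, we also have
$\mn{T_bv}_{H^{1/2}}\le C(\mn{v_\nu}+1)$. Combining these estimates with
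\eqref{garding}, we get
\[
c\mn{v_\nu}^2\le C(\mn{v_\nu}+1).
\]
Thus $T_ev$ stays bounded in $L^2$ as $\nu\to0$. The limit of $e$ is
elliptic of order $s$ where $|x|<3/2$ and $\theta>\theta_0$, and the
lemma follows.
\end{proof}

\begin{prop}\label{regprop}
Let $\rho=\gamma-5/2$ and assume that $\rho\ge m+3$. Then
$u\in H^\sigma$, $A\in C^\rho$ and $Pu-g\in H^{\sigma+m+1}$. Moreover,
$u\in H^{\sigma+m+2}$ microlocally where $\theta\ne0$.
\end{prop}

\begin{proof}
Since $u$ is real and $\theta$ is odd in $\xi$, any regularity of $u$
where $\theta>\theta_0$ also holds where $\theta<-\theta_0$.

We know that $u\in H^4$. Suppose that $u\in H^{s-1/4}$, with
$4\le s\le\sigma$. Using \eqref{paralin} with H\"older exponent $3/2$,
we find that $Pu\in H^{s-1}$. Lemma~\ref{gainlem} with $\theta_0=-1/4$
then gives $u\in H^s$. By induction $u\in H^\sigma\subset C^{2+\rho}$.
Hence $A\in C^\rho$, and \eqref{paralin} gives
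$Pu-g\in H^{\sigma-2+\rho}\subset H^{\sigma+m+1}$.

Next, suppose that $u\in H^{s-1/4}$ microlocally where $\theta>0$, with
$\sigma\le s\le\sigma+m+2$. Let $0<\theta_0<1/2$, and let $\Omega$ be as
in the lemma. Choose a pseudodifferential operator $Q$ of order $0$ whose
symbol has compact support in $x$, is supported where $\theta>0$, and
equals $1$ in a conic neighborhood of $\Omega$. Then $v=Qu\in H^{s-1/4}$
is smooth outside $\ol B_1$. By (b), $P(1-Q)u\in H^{\sigma-2+\rho}$
microlocally on $\Omega$. Also, $g$ is microlocally smooth on $\Omega$,
because $\theta=0$ over the origin. Thus $Pv\in H^{s-1}$ microlocally on
$\Omega$, and the lemma gives $u\in H^s$ where $\theta>\theta_0$. As
$\theta_0>0$ is arbitrarily small, induction completes the proof.
\end{proof}

\section{The Eikonal and Transport Equations}\label{wkbsec}

A bicharacteristic that passes over the origin has $\theta\ne0$ on both
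sides of it. By Proposition~\ref{regprop}, $u$ is more regular there than
the singularity of $g$ permits. To see this we test the equation against
approximate solutions of $Lv=0$.

The constructions below lose a finite number of derivatives, and the
integrations by parts use a finite number. Both numbers depend only on
$m$. Since $A\in C^{\gamma-5/2}$, we can choose $\gamma_0$ so large that
these derivatives exist and Proposition~\ref{regprop} applies.

As $F(0)<0$, the form $p(0,\cdot)$ is nondegenerate and indefinite by
\eqref{pform}. Choose $\xi_0\ne0$ with $p(0,\xi_0)=0$. Then
$\partial_\xi p(0,\xi_0)\ne0$, so near $0$ there is a real solution of
the eikonal equation
\[
p(x,d\varphi)=0,\qquad\varphi(0)=0,\qquad d\varphi(0)=\xi_0 .
\]
Put $X=2\sum A_{jk}(\partial_{x_j}\varphi)\partial_{x_k}$, and choose
coordinates $(r,r')\in\br\times\br^{m-1}$ centered at $0$ in which
$X=\partial_r$. The map $x\mapsto(x,d\varphi(x))$ takes $X$ to $-H_p$.
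Hence $\theta(x,d\varphi(x))$ vanishes at $0$ and has nonzero $r$
derivative there, by \eqref{escape}. Taking first $r_0$ and then $r_1$
small, we obtain
\begin{equation}\label{Kdef}
\theta(x,d\varphi(x))\ne0\quad\text{on }
K=\{r_0\le|r|\le2r_0,\ |r'|\le r_1\}.
\end{equation}

We have
\[
L(e^{i\lambda\varphi}a)
=e^{i\lambda\varphi}\big(i\lambda(X+L\varphi)a+La\big).
\]
Solve the transport equations
\[
(X+L\varphi)a_0=0,\qquad i(X+L\varphi)a_j=-La_{j-1},\quad1\le j\le m,
\]
with data on $r=0$ supported where $|r'|<r_1$, and with $a_0(0)=1$. Take
$\beta\in C_0^\infty(-2r_0,2r_0)$ equal to $1$ on $[-r_0,r_0]$, and put
\[
v_\lambda=e^{i\lambda\varphi}\beta(r)\sum_{j=0}^m\lambda^{-j}a_j,
\qquad\lambda\ge1.
\]
Then
\begin{equation}\label{Lv}
Lv_\lambda=\lambda e^{i\lambda\varphi}a^\lambda+O(\lambda^{-m})
\quad\text{in }L^2.
\end{equation}
Here $a^\lambda$ collects the terms with a derivative of $\beta$. It is
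supported in $K$ and has uniformly bounded derivatives.

We use the following standard consequence of nonstationary phase. Let the
amplitudes $a$ have uniformly bounded derivatives and support in a fixed
compact set $K'$. Let $Q_\lambda$ have symbols $q_\lambda$ that are
bounded in $S^0$. Suppose that $q_\lambda(x,\lambda\xi)$ and its
derivatives are $O(\lambda^{-\infty})$ in a fixed neighborhood of
$\{(x,d\varphi(x)):x\in K'\}$. Then
\begin{equation}\label{nonstat}
\mn{Q_\lambda(e^{i\lambda\varphi}a)}=O(\lambda^{-m-2}).
\end{equation}
Indeed, by a partition of unity we may assume that $d\varphi$ is almost
constant on $\supp a$. Integration by parts disposes of the frequencies
for which $\xi/\lambda$ is not close to this constant. On the remaining
part, $Q_\lambda$ is negligible near $\supp a$ by the assumption on its
symbol, and away from $\supp a$ by the decay of its kernel off the
diagonal.

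\begin{proof}[Proof of Proposition~\ref{modelprop}]
Let $\Pi=\psi(D/\lambda)$, where now
$\psi\in C_0^\infty(\br^m\setminus0)$ is real and equals $1$ near the
values of $d\varphi$ on the support of $v_\lambda$. By \eqref{nonstat},
\[
\mn{(1-\Pi)v_\lambda}_{H^2}=O(\lambda^{-m}).
\]
Write $A=A'+A''$, where $A'$ is a mollification of $A$ with spectrum in
$|\xi|\le c\lambda$, $c$ is small, and
$\mn{A''}_{L^\infty}=O(\lambda^{-\rho})$. For large $\lambda$, the
adjoint of $T_{A'}$ acts on $\Pi v_\lambda$ as multiplication by $A'$,
and $A'$ satisfies \eqref{div}. Therefore
$(P^*-L)\Pi v_\lambda=O(\lambda^{2-\rho})$ in $L^2$. Together with
\eqref{Lv} this gives
\[
P^*\Pi v_\lambda=\lambda e^{i\lambda\varphi}a^\lambda+O(\lambda^{-m})
\quad\text{in }L^2.
\]
The spectrum of the left hand side lies in an annulus where $|\xi|$ is
comparable to $\lambda$. Let $\Pi'=\psi'(D/\lambda)$, with a real
$\psi'\in C_0^\infty(\br^m\setminus0)$, be the identity on this annulus.
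Since $\mn{\Pi'u}=O(\lambda^{-\sigma})$, we obtain
\begin{equation}\label{pair}
\w{Pu,\Pi v_\lambda}
=\lambda\w{\Pi'u,e^{i\lambda\varphi}a^\lambda}+O(\lambda^{-\sigma-m}).
\end{equation}

To estimate the first term, write $\Pi'u=\lambda^{-\sigma}\Pi''U$. Here
$U=\w D^\sigma u\in L^2$, and the symbol of
$\Pi''=\lambda^\sigma\w D^{-\sigma}\Pi'$ is bounded in $S^0$. By
Proposition~\ref{regprop} and \eqref{Kdef}, there is an operator $Q$ of
order $0$ with $QU\in H^{m+2}$, whose symbol is $1$ in a conic
neighborhood of $\{(x,d\varphi(x)):x\in K\}$. Then
$\mn{\Pi''QU}=O(\lambda^{-m-2})$, and \eqref{nonstat} applies to
$(1-Q)^*\Pi''$. So the first term on the right of \eqref{pair} is
$O(\lambda^{-\sigma-m-1})$. As $Pu-g\in H^{\sigma+m+1}$ and
$\sigma>\gamma$, we conclude that
\begin{equation}\label{upper}
\w{\Pi g,v_\lambda}=O(\lambda^{-\sigma-m})=o(\lambda^{-\gamma-m}).
\end{equation}

On the other hand, $\gamma$ is odd and $\delta\kappa\ne0$. Hence
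\eqref{gform} gives
\[
\hat g(\xi)=c_0|\xi|^{-\gamma-m}+O(|\xi|^{-\infty}),\qquad c_0\ne0.
\]
Thus $\Pi g(x)=\lambda^{-\gamma}g_0(\lambda x)+O(\lambda^{-\infty})$,
where $g_0$ is the Schwartz function with
$\hat g_0=c_0\psi|\xi|^{-\gamma-m}$. Since $v_\lambda(x/\lambda)$ is
bounded and tends to $e^{ix\cdot\xi_0}$, dominated convergence gives
\[
\lambda^{\gamma+m}\w{\Pi g,v_\lambda}\to
\int g_0(x)e^{-ix\cdot\xi_0}\,dx=c_0|\xi_0|^{-\gamma-m}\ne0.
\]
This contradicts \eqref{upper}.
\end{proof}

\section{The proof of Theorem \ref{mainthm}}\label{pfsec}

A solution need not satisfy the condition on the Hessian in \eqref{model}
at any place chosen in advance. The following lemma shows that it does so
on one of countably many ellipsoids.

\begin{lem}\label{ballem}
Let $B'\subset\bk^n$ be an open ball, $\ell$ a positive integer and
$\varepsilon_1>0$. There is a real valued $f\in C_0^\ell(B')$ with
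$\mn f_{C^\ell}<\varepsilon_1$ for which \eqref{eq} has no admissible
solution in $C^4(B')$.
\end{lem}

\begin{proof}
Fix an odd $\gamma>\max(\gamma_0,\ell)$, and then $\kappa$ as in
Proposition~\ref{modelprop}, so that $F\in C^\ell$. Choose a closed ball
$B''\subset B'$ and a countable dense set $\mathcal T\subset GL_n(\bk)$.

We can find $T_j\in\mathcal T$, points $x_j$ and numbers $r_j\to0$ with
two properties. First, the ellipsoids $x_j+r_jT_j\ol B_4$ are pairwise
disjoint, do not meet $B''$, and lie in a compact subset of $B'$. Second,
for each $T\in\mathcal T$, every point of $\partial B''$ is a limit point
of the $x_j$ with $T_j=T$. They are chosen one at a time, using that
finitely many of the ellipsoids have positive distance from $B''$.

Take a real $\chi\in C_0^\infty(B_4)$ equal to $1$ on $B_3$. Take a
smooth $f_*\ge0$, not identically zero, with support in the interior of
$B''$. Put
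\[
f(x)=f_*(x)+\sum_j\delta_j|\det T_j|^{-2}
(\chi F)\big(T_j^{-1}(x-x_j)/r_j\big).
\]
We choose $f_*$ and $0<\delta_j\le\varepsilon$ so small that the series
converges in $C^\ell$ and $\mn f_{C^\ell}<\varepsilon_1$. Then $f=f_*$ on
$B''$, and in particular $f=0$ on $\partial B''$.

Suppose that $u\in C^4(B')$ is an admissible solution, and define $A$ and
$L$ by \eqref{Ldef}. Euler's identity gives $Lu=nf$. If $\mathbf n$ is
the exterior normal, then by \eqref{div}
\[
0<n\int_{B''}f=\int_{\partial B''}\w{A\nabla u,\mathbf n}.
\]
So $A(x_*)\ne0$ at some $x_*\in\partial B''$. Since $f(x_*)=0$, the
matrix $\hs u(x_*)$ has rank exactly $n-1$.

Near $x_*$ there are $n-1$ eigenvalues of $\hs u$ that stay away from
zero. Since $f$ takes both signs in every neighborhood of $x_*$, so does
the remaining eigenvalue. If $n\ge3$, admissibility therefore forces the
nonzero eigenvalues at $x_*$ to be positive. If $n=2$, we achieve this by
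replacing $u$ with $-u$ if necessary, which does not change the
determinant. Hence there is $T\in\mathcal T$ with
\[
\mn{{}^tT\,\hs u(x_*)\,\ol T-J}<\varepsilon/2 .
\]
Take a subsequence with $T_j=T$ and $x_j\to x_*$, and put
\[
u_j(x)=r_j^{-2}u(x_j+r_jTx).
\]
Then $\det\hs u_j=\delta_jF$ on $\ol B_3$, and
$\hs u_j\to{}^tT\,\hs u(x_*)\,\ol T$ in $C^2(\ol B_3)$. For large $j$
this contradicts Proposition~\ref{modelprop}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $B$ be an open ball with rational center and radius that meets $E$,
and let $R$ be a positive integer. Let $\mathcal X_{B,R}$ be the set of
$f\in C^\infty_E$ for which \eqref{eq} has an admissible solution on $B$
with $\mn u_{C^5(\ol B)}\le R$. If \eqref{eq} has an admissible $C^5$
solution near a point of $E$, then $f$ belongs to one of these countably
many sets. It suffices to show that each of them is nowhere dense.

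Suppose that the closure of $\mathcal X_{B,R}$ has an interior point
$f_0$. Then there are $\ell\ge1$ and $\varepsilon_1>0$ such that this
closure contains all $f\in C^\infty_E$ with
$\mn{f-f_0}_{C^\ell}<2\varepsilon_1$. Take $x_0\in E\cap B$. Since $f_0$
is flat at $x_0$, cutting it off in a small ball around $x_0$ gives
$f_1\in C^\infty_E$ which vanishes near $x_0$ and satisfies
$\mn{f_1-f_0}_{C^\ell}<\varepsilon_1$. Since $E$ is closed and nowhere
dense, there is an open ball $B'\subset B\setminus E$ on which $f_1=0$.

Let $f_2$ be the function given by Lemma~\ref{ballem} for $B'$, $\ell$
and $\varepsilon_1$. Its mollifications at small scales belong to
$C_0^\infty(B')$ and have $C^\ell$ norm less than $\varepsilon_1$. Adding
them to $f_1$ therefore gives elements of the closure of
$\mathcal X_{B,R}$. Consequently $f_1+f_2$ is the uniform limit on
$\ol B$ of a sequence in $\mathcal X_{B,R}$.

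The corresponding solutions are bounded in $C^5(\ol B)$, so a subsequence
converges in $C^4(\ol B)$. The limit $u$ is admissible, because the
condition in Definition~\ref{adm} is closed. It satisfies
$\det\hs u=f_1+f_2=f_2$ on $B'$, contrary to the choice of $f_2$. This
proves the theorem. By Baire's theorem the residual set is dense, and
Corollary~\ref{cor} is the case $\bk=\bc$, $n=2$, $E=\{0\}$.
\end{proof}

\end{document}
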